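\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}
\newtheorem{example}[Thm]{Example}
\newtheorem{remark}[Thm]{Remark}

\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\II}{\mathbb I}
\newcommand{\M}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\newcommand{\Mb}{\overline M}
\newcommand{\Nb}{\overline N}
\newcommand{\Wb}{\overline W}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tot}{\operatorname{Tot}}

\begin{document}
\title{The modular Deligne conjecture and stable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Kontsevich and Soibelman that the Hochschild homology of a smooth and proper Calabi--Yau category, with a splitting of its Hodge filtration, is a cohomological field theory. The action of the Deligne--Mumford spaces exists on the chain level and is unique up to homotopy. We also answer a question of Salvatore: an operad equivalent to the operad of Riemann surfaces acts on the totalization of every topological modular operad with multiplication.
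\end{abstract}

\maketitle

\section{Introduction}

Each version of the Deligne conjecture names a family of moduli spaces that should act on a Hochschild complex. In genus zero these are the little 2-discs and, in the presence of a duality, the framed little 2-discs. McClure and Smith \cite{MS} and Salvatore \cite{Sa} proved the two statements for totalizations of topological operads. Brav and Rozenblyum \cite{BR} proved the second for general Calabi--Yau categories. In higher genus, Costello \cite{Co1} and Kontsevich and Soibelman \cite{KS} showed that Riemann surfaces \emph{with at least one input} act on the Hochschild chains of a proper Calabi--Yau category; see also Kaufmann \cite{Kau}. This was refined over the integers by Wahl and Westerland \cite{WW}, and in symmetric monoidal $\infty$-categories by Barkan, Steinebrunner and Zhang \cite{BSZ}.

The strongest version was proposed by Kontsevich and Soibelman \cite[Section 11]{KS}. If the category is also smooth, a splitting of the Hodge filtration should extend the action to the Deligne--Mumford spaces of stable curves. Hochschild homology would then be a cohomological field theory \cite{KM}, which is the structure formed by the Gromov--Witten classes of a projective manifold. Our main result (theorem \ref{main}) proves this in all genera, with the unit axiom, for $\Z$-graded categories of dimension $d\geq0$ in characteristic zero. In particular it produces a B-model cohomological field theory for every projective Calabi--Yau manifold. The $\Z/2$-graded case is discussed in remark \ref{periodic}.

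It is known that stable curves arise from smooth ones by trivializing the rotation of the boundary circles. This is due to Drummond-Cole \cite{DC} and Khoroshkin, Markarian and Shadrin \cite{KMS} in genus zero, and to Oancea and Vaintrob \cite{OV} for tree-like curves. The works closest to ours are those of Deshmukh \cite{De}, for properads, and of Tu \cite{Tu}, for the homology of modular operads. Their descriptions of the whole compactification use gluing along a copairing. That is an operation without inputs, and the theorem of Costello and Kontsevich--Soibelman supplies no such operations. Their existence is predicted by the cobordism hypothesis \cite{Lu}, which we do not use. Costello \cite{Co2} and C\u ald\u araru, Costello and Tu \cite{CCT} worked around the restriction to define numerical invariants, and it is still present in recent work such as \cite{Ul}.

Our main tool removes the restriction. Theorem \ref{positive} says that passing from a modular operad to its operations with at least one input is fully faithful up to homotopy. It is an algebraic analogue of the positive boundary theorem of \cite{GMTW}. The proof rests on a contractible space of acyclic orientations of a graph.

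We also settle the topological question at the end of \cite{Sa}. Theorem \ref{top} gives a strict action of a model of the surface operad on the totalization of a modular operad with multiplication.

Sections \ref{operads} and \ref{moduli} introduce the operads. Section \ref{tot} treats the topological statement and is not needed later. Section \ref{input} contains the theorem on operations with an input, and section \ref{stable} the main theorem. The appendix proves the comparison between smooth and stable curves in the form that we use.

\section{Modular operads and properads}\label{operads}

We fix a field $\K$ of characteristic zero. Complexes are graded cohomologically, and $C_*$ denotes normalized singular chains, placed in degrees $\leq0$.

A \emph{graph} $\Gamma$ is finite and connected, and has at least one vertex and at least one leg (unpaired half-edge). Loops and multiple edges are allowed. A vertex $v$ has a genus $g_v\geq0$ and a set of half-edges $S_v$, necessarily non-empty. The \emph{type} of $\Gamma$ is $(g,S)$, where $g=b_1(\Gamma)+\sum g_v$ and $S$ is the set of legs. Automorphisms fix the legs. A type is \emph{stable} if $2g-2+|S|>0$.

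A \emph{collection} $E$ consists of complexes $E(g,S)$, for $g\geq0$ and $S$ finite and non-empty, functorial in bijections of $S$. We put $E(\Gamma)=\bigotimes_vE(g_v,S_v)$.

\begin{defi}
A \emph{modular operad} is a collection $P$ with equivariant and associative compositions $P(\Gamma)\to P(g,S)$ along the graphs of type $(g,S)$, and with a symmetric unit in $P(0,2)$.
\end{defi}

Unlike \cite{GK} we allow unstable types and omit $S=\emptyset$. The initial modular operad $\II$ is spanned by the unit. The free modular operad on $E$ is
$$F(E)(g,S)=\II(g,S)\oplus\bigoplus_\Gamma E(\Gamma)_{\Aut\Gamma}.$$

\begin{defi}
A \emph{positive properad} $Q$ consists of complexes $Q(g;I,J)$, with a non-empty set of inputs $I$ and any finite set of outputs $J$. It has an identity in $Q(0;1,1)$, and equivariant associative compositions along the directed graphs without directed cycles in which every vertex has an input. It is \emph{paired} if a symmetric cycle $b\in Q(0;2,0)$ of degree zero is given.
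\end{defi}

\begin{example}
A modular operad $P$ defines a paired properad $P^+$ by
$$P^+(g;I,J)=P(g,I\sqcup J).$$
The unit of $P$ serves both as the identity and as $b$. The functor $P\mapsto P^+$ has a left adjoint, which we denote by $L$.
\end{example}

\begin{example}\label{end}
Let $H$ be a complex and $d$ an integer. The positive properad $\End_H$ has $\End_H(g;I,J)=\operatorname{Hom}(H^{\otimes I},H^{\otimes J})$, regraded so that maps of degree $2d(g-1+|J|)$ have degree zero. This even shift is additive under composition. A pairing on $\End_H$ is a symmetric form $b$ of degree $-2d$ on $H$. If $H$ is finite dimensional and $b$ is non-degenerate, then the complexes $\EE_H(g,S)=\End_H(g;S,\emptyset)$ form a modular operad under contraction with $b^{-1}$, and $\EE_H^+\cong\End_H$.
\end{example}

Modular operads and paired properads are algebras over coloured operads. We use the following facts about such algebras in characteristic zero \cite{Hi,PS}. They form a model category whose weak equivalences are the quasi-isomorphisms and whose fibrations are the surjections. Homotopy colimits of simplicial objects are computed on the underlying complexes. We write $\Map$ for the derived mapping space, and call its points \emph{derived morphisms}.

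The category of modular operads is left proper. Indeed, the result of attaching a cell to $P$ is filtered by the number of occurrences of the cell. Its graded pieces are sums over bipartite graphs of tensor products of copies of the cell and components of $P$, modulo finite groups. These preserve quasi-isomorphisms in $P$. Hence pushouts along a cofibration $A\to B$ are homotopy pushouts, and homotopy classes of morphisms $B\to P$ under $A$ are the components of a homotopy fibre of $\Map(B,P)\to\Map(A,P)$.

\section{Moduli operads}\label{moduli}

Let $\M(g,S)$ be the moduli space of connected Riemann surfaces of genus $g$ with parametrized boundary circles labelled by $S$. We allow infinitely thin annuli. Gluing makes $\M$ a topological modular operad. We shall use the compact model of Kimura, Stasheff and Voronov \cite{KSV}.

\begin{defi}
For a stable type, a point of $\NN(g,S)$ is a stable curve with a real tangent ray at each marked point, and a ray in the tensor product of the two tangent lines at each node. Composition joins two marked points into a node and multiplies their rays. We put $\NN(0,2)=S^1$, acting by rotation of the rays. The space $\NN(0,1)$ is a point, the \emph{cap}, and composing with it forgets a marked point. If a rational component has to be contracted, its two remaining rays are multiplied, using the canonical isomorphism $T_0\mathbb P^1\otimes T_\infty\mathbb P^1\cong\mathbb C$.
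\end{defi}

Real blow-up at the marked points and nodes, followed by the gluing that the rays prescribe, turns a point of $\NN$ into a surface with parametrized boundary. Both $\M(g,S)$ and $\NN(g,S)$ are classifying spaces of the mapping class group of this surface. Consider the triples formed by a point of $\M$, a point of $\NN$ and an isotopy class of homeomorphisms between their surfaces. They are the objects of a modular operad in groupoids that is equivalent to the fundamental groupoid of either side. So $\M$ and $\NN$ are equivalent modular operads.

Let $\Mb(g,S)$ be the coarse Deligne--Mumford space, and a point in the types $(0,1)$ and $(0,2)$. Forgetting the rays is a morphism $p:\NN\to\Mb$. We put
$$N=C_*(\NN),\qquad\Nb=C_*(\Mb).$$
Let $N^\circ$ and $\Nb^\circ$ be the suboperads obtained by omitting the type $(0,1)$. Let $R\subset N$ be the part of type $(0,2)$, that is the algebra $C_*(S^1)$, and let $D\subset N$ consist of $R$ and the cap. The augmentation is a morphism $R\to\II$.

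The number $2g-2+|S|$ is additive over the vertices of a graph. So we can factor $R\to N^\circ$ as a cofibration $R\to W$ followed by a quasi-isomorphism, attaching cells (free orbits of the symmetric groups) in stable types only. In a stable type, $W$ is spanned by graphs with a cell at each vertex and an element of $R$ on each edge and leg. The pushout $\Wb=\II\sqcup_RW$ is obtained by applying the augmentation to all these elements.

\begin{prop}\label{quotient}
The morphism $\Wb\to\Nb^\circ$ induced by $p$ is a quasi-isomorphism. Thus $\Nb^\circ$ is the homotopy pushout of $\II\leftarrow R\to N^\circ$.
\end{prop}

This is a variant of the theorems of Deshmukh \cite{De} and Tu \cite{Tu}. It is proved in the appendix.

\section{The topological modular Deligne conjecture}\label{tot}

In this section $O$ is a modular operad in compactly generated spaces. We do not ask for a genus grading; if there is one, we take the union over all genera. A \emph{multiplication} on $O$ is a morphism of cyclic operads from the associative operad. It gives a point of $O(S)$ for each cyclic order on $S$. A modular operad in based spaces has a multiplication given by its base points. As for any operad with multiplication, the spaces $O^n=O(\{0,\dots,n\})$ form a cosimplicial space $O^*$ \cite{MS}.

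The modular operad in sets generated by the associative operad consists of the homeomorphism types of compact connected oriented surfaces with disjoint labelled intervals in the boundary, composed by gluing intervals \cite{CL,Do}. So such a surface $\sigma$, with intervals labelled by $S$, defines a point $m_\sigma\in O(S)$, compatibly with gluing.

Let $\Pi(k)$ be the fundamental groupoid of $\coprod_g\M(g,\{0,\dots,k\})$. This is an operad in groupoids, whose classifying space is equivalent to the operad underlying $\M$. We view an object as a surface $\Sigma$, thickening the thin annuli, and a morphism as an isotopy class of homeomorphisms. The surface has an output circle $\partial_0$ and input circles $\partial_1,\dots,\partial_k$. They have base points and orientations that match under gluing.

\begin{defi}
An \emph{arc system} of type $(n_1,\dots,n_k;n)$ on $\Sigma$ consists of the following data:
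\begin{enumerate}
\item cyclically ordered marked points $y_0,\dots,y_n\in\partial_0$, where $y_0$ is the base point;
\item disjoint embedded arcs, of which $n_i+1$ go from $\partial_i$ to $\partial_0$, avoiding base points and marked points.
\end{enumerate}
The set of isotopy classes is $A_\Sigma(n_1,\dots,n_k;n)$. The arcs from $\partial_i$ are numbered $0,\dots,n_i$, starting after the base point. The segment of $\partial_i$ preceding arc $j$ is \emph{window} $j$. The segment of $\partial_0$ following $y_j$ is \emph{gap} $j$.
\end{defi}

Such arcs, and their composition, go back to \cite{KLP,Kau}. Let $\alpha$ be a system on $\Sigma$ and $\beta$ a system on $\Sigma'$ with $n_i+1$ marked points. Glue the output of $\Sigma'$ to $\partial_i$ so that $y_j$ falls in window $j$. Replace arc $j$ from $\partial_i$ by parallel copies that prolong the arcs of $\beta$ ending in gap $j$; if there are none, delete it. This defines a system $\alpha\circ_i\beta$ on $\Sigma\circ_i\Sigma'$. Taking parallel copies is associative, so these compositions satisfy the axioms of an operad with colours $n\geq0$.

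A system $\alpha$ defines a map $O^{n_1}\times\dots\times O^{n_k}\to O^n$. Cut $\Sigma$ along the arcs. Each piece $\sigma$ has a non-empty set of boundary intervals: its windows, and small intervals around its marked points. We define $\alpha(a_1,\dots,a_k)$ by composing all the $m_\sigma$ with the $a_i$, joining leg $j$ of $a_i$ to window $j$ of $\partial_i$.

\begin{lem}\label{compose}
The map defined by $\alpha\circ_i\beta$ is obtained by substituting the map of $\beta$ in the $i$-th variable of the map of $\alpha$.
\end{lem}

\begin{proof}
In the substitution, we may first compose the pieces of $\alpha$ and $\beta$ along the windows of $\partial_i$. This gives the pieces of $\Sigma\circ_i\Sigma'$ cut along the arcs from the other inputs of $\Sigma$ and along trees $T_j$. Here $T_j$ is the union of arc $j$ from $\partial_i$, gap $j$, and the $r$ arcs of $\beta$ ending in that gap. For $r>0$, cutting along the $r$ prolonged arcs instead only adds discs along unlabelled intervals of the boundary. For $r=0$ the tree is a slit from the unlabelled boundary. In both cases the homeomorphism types of the pieces are those of $\alpha\circ_i\beta$.
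\end{proof}

A monotone map $f:[m]\to[n]$ defines a system on the unit annulus: arc $j$ ends in gap $f(j)$, and all arcs avoid the straight segment between the base points. These systems act on $O^*$ by the cosimplicial operators. Composition with them makes $A_\Sigma$ simplicial in each $n_i$ and cosimplicial in $n$. Let $Y^n_\Sigma$ be its realization in the $k$ simplicial directions, and put $X(\Sigma)=\Tot(Y^*_\Sigma)$.

\begin{lem}\label{arcs}
The space $X(\Sigma)$ is contractible.
\end{lem}

\begin{proof}
For $k=0$ it is a point, so let $k>0$. A point of $Y^n_\Sigma$ is a system with weights on the arcs, of sum one at each input. Arcs of weight zero are deleted, and parallel arcs not separated by a base point or a marked point are merged. Forget $y_1,\dots,y_n$, and record the total weight ending between $y_0$ and $y_j$, divided by $k$. This is a cosimplicial homeomorphism $Y^*_\Sigma\cong Y^0_\Sigma\times\Delta^*$. Its inverse regards the arcs as bands and splits them at the recorded positions. Thus $X(\Sigma)\cong Y^0_\Sigma\times\Tot(\Delta^*)$, and the second factor is convex.

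The first factor is a regular cell complex whose cells are products of simplices. Its face poset consists of the sets of isotopy classes of arcs that can be realized disjointly and include an arc from each input. We show by Hatcher's surgery \cite{Ha} that the inclusion of any finite subposet is null-homotopic. Put the finitely many arcs involved in pairwise minimal position. Choose a system $\gamma$ transverse to them, with one arc from each input. Number the intersection points with $\gamma$ as $z_1,\dots,z_q$, so that on each arc of $\gamma$ the points nearer to $\partial_0$ come first.

For an arc $a$, let $f_j(a)$ follow $a$ from its input until it first meets $\{z_1,\dots,z_j\}$, and then run beside $\gamma$ to $\partial_0$. If $a$ misses these points, let $f_j(a)=a$. For a face $\tau$ the arcs of $f_j(\tau)$ are disjoint, once they are nested beside $\gamma$. The passage to $f_{j+1}(\tau)$ changes at most the arc through $z_{j+1}$. Its replacement is disjoint from all of $f_j(\tau)$, since no arc of $f_j(\tau)$ crosses $\gamma$ between $z_{j+1}$ and $\partial_0$. So we have inclusions of poset maps
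$$f_j\subset f_j\cup f_{j+1}\supset f_{j+1},\qquad f_q\subset f_q\cup\gamma\supset\gamma.$$
They connect the inclusion $f_0$ to a constant map.
\end{proof}

\begin{Thm}\label{top}
There is an operad $\M'$, equivalent to the operad of Riemann surfaces of all genera, that acts on $\Tot(O^*)$ for every modular operad with multiplication $O$.
\end{Thm}

\begin{proof}
We use the condensation procedure of \cite{MS,BB}. Take $\xi\in X(\Sigma)$, $\xi'\in X(\Sigma')$ and $t\in\Delta^n$, and write
$$\xi(t)=[\alpha;t_1,\dots,t_k],\qquad\xi'(t_i)=[\beta;s_1,\dots,s_l].$$
For $a_1,\dots,a_k\in\Tot(O^*)$ define
\begin{align*}
(\xi\circ_i\xi')(t)&=[\alpha\circ_i\beta;t_1,\dots,t_{i-1},s_1,\dots,s_l,t_{i+1},\dots,t_k],\\
\xi(a_1,\dots,a_k)(t)&=\alpha(a_1(t_1),\dots,a_k(t_k)).
\end{align*}
These do not depend on the representatives, because $\xi'$ and the $a_i$ are cosimplicial maps. The first formula gives associative, unital and equivariant compositions $X(\Sigma)\times X(\Sigma')\to X(\Sigma\circ_i\Sigma')$. The second is compatible with them by lemma \ref{compose}.

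Let $\M'(k)$ be the classifying space of the action groupoid of $\Pi(k)$ on the spaces $X(\Sigma)$. Classifying spaces preserve products, so $\M'$ is an operad. By lemma \ref{arcs} its projection to the classifying space of $\Pi$ is a weak equivalence. The second formula is invariant under homeomorphisms of $\Sigma$. It therefore defines an action of the operad of orbit spaces, and hence of $\M'$.
\end{proof}

By Tillmann's theorem \cite{Ti}, it follows that $\Tot(O^*)$ is weakly equivalent to an infinite loop space whenever it is group-like.

\section{Operations with at least one input}\label{input}

For a non-empty finite set $S$, let $B_S\subset[0,1]^S$ be the cubical subcomplex defined by $\max_st_s=1$. The \emph{support} of a point is the set of $s$ with $t_s>0$. It is constant on open cells. Radial projection identifies $B_S$ with the simplex on $S$ and preserves supports.

Let $\Gamma$ be a graph with legs $I\sqcup J$, where $I\neq\emptyset$. A point $t\in\prod_vB_{S_v}$ has a coordinate $t_h$ for each half-edge $h$. Draw an arrow from $v$ to $w$ for each half-edge $h$ at $v$ with $t_h>0$ whose partner is at $w$.

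\begin{defi}
The subcomplex $B_{\Gamma,I}\subset\prod_vB_{S_v}$ consists of the points $t$ that vanish on $J$ and whose arrows form no directed cycle. Cycles of length one and two are also forbidden.
\end{defi}

This is a subcomplex because both conditions persist when the support shrinks.

\begin{lem}\label{orient}
The complex $B_{\Gamma,I}$ is contractible.
\end{lem}

\begin{proof}
The graph is connected and $I\neq\emptyset$. So we can order the vertices $v_1,\dots,v_n$ and choose a half-edge $h_i$ at $v_i$ that either belongs to $I$ or leads to an earlier vertex. View the factors as simplices. For $i=1,\dots,n$ in turn, move the coordinate at $v_i$ linearly to the vertex $h_i$ of its simplex.

At the $i$-th stage the only new arrow goes from $v_i$ to an earlier vertex. By then every arrow leaving an earlier vertex goes to a still earlier one. So no cycle is created, and the homotopy stays in $B_{\Gamma,I}$. It ends at the point $(h_1,\dots,h_n)\in B_{\Gamma,I}$.
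\end{proof}

We use these complexes to resolve $F(E)^+$. The device of resolving a single operation by its non-empty sets of inputs resembles the Koszul resolution in \cite{CCT}. Write $c_*$ for cellular chains, and put
$$E'(g,S)=E(g,S)\otimes c_*(B_S).$$
Define $Q(E)\subset F(E')^+$ by
$$Q(E)(g;I,J)=\II^+(g;I,J)\oplus\bigoplus_\Gamma\big(E(\Gamma)\otimes c_*(B_{\Gamma,I})\big)_{\Aut\Gamma}.$$

\begin{prop}\label{resolution}
The subcomplexes $Q(E)$ form a cofibrant paired properad. The augmentation $Q(E)\to F(E)^+$ is a quasi-isomorphism, and $LQ(E)\cong F(E')$.
\end{prop}

\begin{proof}
In a properadic composition every new edge joins an output, where $t=0$, to an input of a later operation. So all new arrows go from later operations to earlier ones, and no cycle appears. Composing with $b$ either joins two outputs, which creates no arrow, or turns an output into an input. Thus $Q(E)$ is a paired subproperad. The statement about the augmentation follows from lemma \ref{orient}, since coinvariants of finite groups are exact.

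Let $Z(g;I,J)\subset E'(g,I\sqcup J)$ be spanned by the tensors whose cell has support exactly $I$. We claim that, ignoring differentials, $Q(E)$ is the free paired properad on $Z$. Apart from $\II^+$, this free object is spanned by directed graphs without directed cycles, with vertices labelled by $Z$ or by $b$. The vertices labelled by $b$ are bivalent sinks. Erasing them loses no information, and leaves a graph labelled by $Z$ subject to exactly these conditions:
\begin{enumerate}
\item an edge joins an output to an input, or an output to an output;
\item a leg in $J$ is an output of its vertex, while a leg in $I$ may be of either kind;
\item the edges from outputs to inputs form no directed cycle.
\end{enumerate}
The inputs of a vertex are the support of its cell. So these conditions say precisely that the product of the cells lies in $B_{\Gamma,I}$. This proves the claim.

Modulo the differential of $E$, the boundary of a generator is a sum of generators with cells of smaller dimension, possibly composed with $b$. All complexes of representations of finite groups over $\K$ are cofibrant. So attaching the generators in order of the dimension of their cells shows that $Q(E)$ is cofibrant.

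Finally, the inclusion of $Q(E)$ is adjoint to a morphism $LQ(E)\to F(E')$. Ignoring differentials, its source is free on
$$\bigoplus_{S=I\sqcup J}Z(g;I,J)=E'(g,S),$$
and the morphism is the identity on these generators. It is therefore an isomorphism.
\end{proof}

\begin{Thm}\label{positive}
For all modular operads $P$ and $P'$, the map
$$\Map(P,P')\longrightarrow\Map(P^+,P'^+)$$
to the mapping space of paired properads is a weak equivalence.
\end{Thm}

\begin{proof}
The functor $P\mapsto P^+$ preserves fibrations and weak equivalences. So it suffices to show that the derived counit $\mathbb LL(P^+)\to P$ is a quasi-isomorphism. For $P=F(E)$, proposition \ref{resolution} identifies it with $F(E')\to F(E)$. This is a quasi-isomorphism because each $B_S$ is contractible.

For general $P$, take the simplicial resolution by free operads $P_n=F^{n+1}(P)$. Its augmentation to $P$ has an extra degeneracy on underlying complexes. Hence $P$ is the homotopy colimit of the $P_n$, and $P^+$ is the homotopy colimit of the $P_n^+$. Since $\mathbb LL$ preserves homotopy colimits, the counit for $P$ is a homotopy colimit of quasi-isomorphisms.
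\end{proof}

The same resolution shows that all stable curves can be reached without a copairing.

\begin{Thm}\label{posquot}
The properad $(\Nb^\circ)^+$ is the homotopy pushout of $\II^+\leftarrow R^+\to(N^\circ)^+$.
\end{Thm}

\begin{proof}
By proposition \ref{quotient} it is enough to show that
$$\II^+\sqcup^h_{R^+}P^+\longrightarrow(\II\sqcup^h_RP)^+$$
is a quasi-isomorphism for every $P$ under $R$. Both sides preserve homotopy colimits of simplicial objects, so we may take $P=R\sqcup F(E)$. If $R^+\sqcup^hQ(E)\to P^+$ is a quasi-isomorphism, the map above becomes $Q(E)\to F(E)^+$ and we are done.

Choose a cofibrant replacement $A\to R^+$ concentrated in the types $(0;1,1)$ and $(0;2,0)$. The coproduct $A\sqcup Q(E)$ is described by the graphs of the proof of proposition \ref{resolution}, with an element of $A$ on every edge and leg. Filtering by the dimension of the cells shows that it is quasi-isomorphic to
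$$R^+\sqcup Q(E)=R^+\oplus\bigoplus_\Gamma\big(E(\Gamma)\otimes R^{\otimes(\text{edges and legs})}\otimes c_*(B_{\Gamma,I})\big)_{\Aut\Gamma}.$$
By lemma \ref{orient} this maps quasi-isomorphically to $P^+$.
\end{proof}

So an action of the surfaces with an input extends to stable curves with an input as soon as its restriction to the annuli $R^+$ factors, up to homotopy, through $\II^+$. This holds on any complex, with no finiteness or non-degeneracy assumption.

\section{Stable curves and the Deligne conjecture}\label{stable}

\begin{defi}[\cite{KM}]\label{cohft}
Let $H$ be a finite dimensional graded vector space with a non-degenerate symmetric form $b$ of degree $-2d$ and a vector $1\in H^0$. A \emph{cohomological field theory with unit}, of dimension $d$, is a family of $\Sigma_n$-equivariant maps
$$\Omega_{g,n}:H^{\otimes n}\to H^*(\Mb_{g,n};\K),\qquad2g-2+n>0,$$
of degree $2d(g-1)$, with the following properties.
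\begin{enumerate}
\item The pullback of $\Omega$ along a gluing map, separating or not, is obtained from the classes $\Omega$ of the normalization by contraction with $b^{-1}$.
\item For the forgetful map $\pi$ we have $\Omega_{g,n+1}(a_1,\dots,a_n,1)=\pi^*\Omega_{g,n}(a_1,\dots,a_n)$. Also $\Omega_{0,3}(a_1,a_2,1)=b(a_1,a_2)$.
\end{enumerate}
\end{defi}

As in \cite{Co1}, a \emph{Calabi--Yau category} of dimension $d$ is a unital $\Z$-graded $A_\infty$-category over $\K$ with finite dimensional morphism complexes and a non-degenerate cyclic pairing of degree $-d$. In particular it is proper. We use three known results.

\begin{Thm}\label{known}
Let $\CC$ be a Calabi--Yau category of dimension $d$. Shift its Hochschild chain complex so that the cohomology is $H^j=HH_{d-j}(\CC)$.
\begin{enumerate}
\item {\rm(Costello, Kontsevich--Soibelman \cite{Co1,KS}; see also \cite{WW,CCT}.)} A positive properad quasi-isomorphic to $C_*(\M)^+$ acts on this complex, with the degrees of example \ref{end}. The circle acts by Connes' operator, and the annulus with two inputs induces the Mukai pairing on $H$, up to sign.
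\item {\rm(Shklyarov \cite{Sh}.)} If $\CC$ is smooth, then $H$ is finite dimensional and the Mukai pairing is non-degenerate.
\item {\rm(Kaledin \cite{Kal}.)} If $\CC$ is smooth, then the spectral sequence from $H[[u]]$ to negative cyclic homology degenerates.
\end{enumerate}
\end{Thm}

In \cite{Co1} the chains are twisted by a power of a determinant line. The shift by $d$ turns this twist into the even shift of example \ref{end}.

From now on $\CC$ is smooth. Actions of cofibrant properads transfer along quasi-isomorphisms of complexes \cite{Fr}. So we have a derived morphism of paired properads
\begin{equation}\label{tcft}
N^+\longrightarrow\End_H\cong\EE_H^+,
\end{equation}
where the form $b$ on $H$ is the one defined by the annulus. By theorem \ref{positive} it comes from a derived morphism of modular operads $\phi:N\to\EE_H$.

\medskip
\emph{Splittings}

We describe the restriction of $\phi$ to $D$. Let $u$ have degree $2$, and let $*$ denote the transposition in type $(0,2)$. Let $D_\infty$ be freely generated by the coefficients of a series $\rho(u)=\sum_{i\geq1}\rho_iu^i$ of type $(0,2)$ and degree $1$, and a series $\omega(u)=\sum_{i\geq0}\omega_iu^i$ of type $(0,1)$ and degree $0$, with
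$$\rho(-u)^*=-\rho(u),\qquad d\rho=-\rho^2,\qquad d\omega=-\rho\,\omega.$$
Send $\rho_1$ to the fundamental cycle of $S^1$, $\omega_0$ to the cap, and the other generators to zero. This makes $D_\infty$ a cofibrant replacement of $D$. Indeed its two components are the cobar resolutions of the exterior algebra $H_*(S^1)$ and of its trivial module.

Fix a morphism $D_\infty\to\EE_H$ representing the restriction of $\phi$. It consists of a differential $\rho(u)$ on $H[[u]]$ and a cycle $\omega(u)$. This is the negative cyclic complex, transferred to $H$. The first non-zero $\rho_i$ would be a non-zero differential in the spectral sequence of theorem \ref{known}. Hence $\rho=0$, and $H[[u]]$ is the negative cyclic homology. We write $1=\omega_0$. This vector is the unit of the pair of pants product on $H$.

\begin{defi}
A \emph{splitting} is a series $s(u)\in\mathrm{id}+u\End(H)[[u]]$ of degree zero such that
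$$s(-u)^*s(u)=\mathrm{id},\qquad s(u)\,1=\omega(u).$$
\end{defi}

Thus $s$ lifts Hochschild homology to negative cyclic homology, compatibly with the pairing and the unit. Put $r=-\log s$, so that $r(-u)^*=-r(u)$. The formulas
$$\rho\mapsto-r\,dt,\qquad\omega\mapsto e^{tr}\omega(u)$$
define a morphism $D_\infty\to\EE_H\otimes\K[t,dt]$. This is a path from $\phi|_D$ to the morphism $\epsilon:D\to\EE_H$ that is the augmentation on $R$ and sends the cap to $1$. We call it the \emph{path of the splitting}.

\begin{lem}\label{exist}
If $d\geq0$ then a splitting exists.
\end{lem}

\begin{proof}
We may assume $H\neq0$. Then $1\neq0$, and there is $e\in H^{2d}$ with $b(e,1)=1$. Suppose that $\omega=1+u^jw+O(u^{j+1})$ with $j\geq1$. Then $w\in H^{-2j}$, so $b(w,1)=0$ for degree reasons. The operator
$$r_j(x)=-b(e,x)\,w+(-1)^jb(w,x)\,e$$
satisfies $r_j^*=(-1)^{j-1}r_j$ and $r_j(1)=-w$. So $\exp(u^jr_j)$ satisfies the first condition on a splitting, and carries $\omega$ to $1+O(u^{j+1})$. Since $H$ is bounded, finitely many such steps carry $\omega$ to $1$. The inverse of their product is a splitting.
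\end{proof}

\begin{Thm}\label{main}
Let $\CC$ be a smooth Calabi--Yau category of dimension $d\geq0$ over a field of characteristic zero, and let $H^j=HH_{d-j}(\CC)$.
\begin{enumerate}
\item The action \eqref{tcft} extends, uniquely up to homotopy, to a derived morphism of modular operads $\phi:N\to\EE_H$.
\item Splittings exist. For each splitting there is a derived morphism $\bar\phi:\Nb^\circ\to\EE_H$, with a homotopy from $\phi|_{N^\circ}$ to $\bar\phi\,p$ that restricts on $R$ to the path of the splitting. This pair is unique up to homotopy.
\item The classes $\Omega_{g,n}$, $n\geq1$, that $\bar\phi$ induces on homology extend uniquely to a cohomological field theory with unit, of dimension $d$.
\end{enumerate}
\end{Thm}

\begin{proof}
Part (1) is theorem \ref{positive}. Part (2) follows from lemma \ref{exist} and the universal property of the homotopy pushout in proposition \ref{quotient}. On homology $\bar\phi$ is a morphism of graded modular operads. This says that the classes $\Omega_{g,n}$ with $n\geq1$ are equivariant, have the right degree, and satisfy the gluing axiom. It remains to prove the unit axiom and to treat $n=0$.

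\medskip
\emph{The unit axiom.}
Factor $D\to N$ as a cofibration $D\to V$ followed by a trivial fibration. The morphism $\phi$ and the path of the splitting determine a strict morphism $V\to\EE_H$ extending $\epsilon$. Lift $W\to N$ to a morphism $\iota:W\to V$ under $R$. It is a quasi-isomorphism in every type except $(0,1)$. Put $\overline V=\II\sqcup_RV$. We have morphisms
$$\Wb\xrightarrow{\ \iota\ }\overline V,\qquad\Nb\longleftarrow\overline V\longrightarrow\EE_H,$$
and the composite $\Wb\to\EE_H$ represents $\bar\phi$.

Let $W'$ consist of the complexes $W(g,S\sqcup\{x\})$ of stable type with $S\neq\emptyset$, and let $\kappa$ denote composition with the cap at $x$. Consider maps from $W'$ to $W$ or $V$ that send type $(g,S\sqcup\{x\})$ to type $(g,S)$. Call such a map \emph{linear} if it has these properties:
\begin{itemize}
\item it commutes with relabellings, contractions and compositions with elements of $W$, at the legs other than $x$;
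\item it is equivariant for the action of $R$ at $x$, where $R$ acts on the target by the augmentation.
\end{itemize}
The chain map $\kappa\iota$ is linear. Each graph spanning $W'$ has a distinguished vertex, the one carrying $x$. So a linear map is freely determined by its values on the cells of $W$ with one leg chosen as $x$.

We construct a linear chain map $\lambda:W'\to W$ and a linear map $h:W'\to V$ of degree $-1$ such that
\begin{equation}\label{homotopy}
\kappa\iota-\iota\lambda=dh+hd.
\end{equation}
Proceed in the order in which the cells are attached. For a cell $e$ of type $(g,S\sqcup\{x\})$, both maps are already defined on $de$. The element $\lambda(de)$ is a cycle, and
$$\iota\lambda(de)=d(\kappa\iota e-h\,de).$$
Since $(g,S\sqcup\{x\})$ is stable, $(g,S)$ is not the type $(0,1)$. So the cone of $\iota$ is acyclic in type $(g,S)$. We can therefore choose $\lambda e$ and $he$ with
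$$d\lambda e=\lambda\,de,\qquad dhe=\kappa\iota e-h\,de-\iota\lambda e.$$
This completes the induction.

By linearity $\lambda$ and $h$ descend to $\Wb$ and $\overline V$. Let $z\in\Wb(g,S\sqcup\{x\})$ be a cycle. By \eqref{homotopy}, $\kappa\iota z$ and $\iota\lambda z$ are homologous in $\overline V$. In $\Nb$ the operation $\kappa$ is $\pi_*$, so $[\lambda z]=\pi_*[z]$. In $\EE_H$ it is insertion of $1$. Therefore
$$\langle\Omega_{g,n+1}(a_1,\dots,a_n,1),[z]\rangle=\langle\Omega_{g,n}(a_1,\dots,a_n),\pi_*[z]\rangle,$$
where $\Omega_{0,2}$ stands for $b$. By proposition \ref{quotient} every homology class has the form $[z]$. This proves the unit axiom for $n\geq1$.

\medskip
\emph{Curves without marked points.}
Let $g\geq2$ and $\gamma=\Omega_{g,1}(1)$. Consider the forgetful maps of stacks $p_1,p_2:\Mb_{g,2}\to\Mb_{g,1}$ and $\pi:\Mb_{g,1}\to\Mb_g$. By the unit axiom, $p_1^*\gamma=\Omega_{g,2}(1,1)=p_2^*\gamma$. The space $\Mb_{g,2}$ maps birationally onto the fibre square of $\pi$, so $\pi^*\pi_*=p_{1*}p_2^*$. The cotangent class $\psi$ satisfies $\pi_*\psi=2g-2$. Hence
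$$\pi^*\pi_*(\psi\gamma)=p_{1*}(p_2^*\psi\cdot p_1^*\gamma)=(2g-2)\gamma.$$
Thus $\Omega_{g,0}=\pi_*(\psi\gamma)/(2g-2)$ satisfies the unit axiom. Forgetful maps are injective on cohomology, so it is the only class that does. For the same reason its gluing identities can be checked after adding a marked point with the insertion $1$. They then follow from the case $n=1$.
\end{proof}

\begin{example}
Let $X$ be a smooth projective complex variety of dimension $d$ with a holomorphic volume form. Its derived category is smooth and proper, and is Morita equivalent to a Calabi--Yau category in the above sense \cite{KS,AT}. Theorem \ref{main} associates to each splitting a cohomological field theory with unit on
$$H^j=\bigoplus_{p+q=j}H^q(X,\Lambda^pT_X).$$
Its classes have the same degrees as the Gromov--Witten classes of a Calabi--Yau manifold of dimension $d$.
\end{example}

\begin{remark}\label{periodic}
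Kontsevich and Soibelman also consider $\Z/2$-graded categories, with the degeneration in theorem \ref{known}(3) as a hypothesis. Our proofs apply to them if $\EE_H$ is regarded as a $2$-periodic $\Z$-graded operad. Only lemma \ref{exist} uses the $\Z$-grading of $H$. Degeneration gives $\rho=0$, which suffices for $\bar\phi$ and for the gluing axiom with $n\geq1$. The rest of part (3) holds whenever a splitting exists.
\end{remark}

\emph{Further directions}

We expect the integrals of the classes $\Omega_{g,n}$ against monomials in the cotangent classes to be the categorical enumerative invariants of \cite{Co2,CCT}. We also expect a change of splitting to act by Givental's formula. Neither comparison is proved here.

\section{Appendix: comparison of smooth and stable curves}

We prove proposition \ref{quotient}. We shall use the following fact. Let $T\to T'$ be a surjection of tori, and let $T$ act with finite stabilizers on a finite $T$-CW pair $(Y,Y_0)$. Then
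\begin{equation}\label{borel}
C_*(Y,Y_0)\otimes^{\mathbb L}_{C_*(T)}C_*(T')\longrightarrow C_*(Y\times_TT',Y_0\times_TT')
\end{equation}
is a quasi-isomorphism. Indeed the source computes the homology of the homotopy quotient, and finite groups are acyclic over $\K$.

Fix a stable type $(g,S)$. Filter $W(g,S)$ and $\Wb(g,S)$ by the spans of the graphs with at least $j$ edges. The differential replaces a vertex by a graph, so it preserves these filtrations. Filter $\NN(g,S)$ and $\Mb(g,S)$ by the closed subspaces of curves with at least $j$ nodes, and write $\partial$ for the subspace with $j=1$. The four filtrations are finite, and the maps $W\to N$ and $\Wb\to\Nb$ preserve them.

Let $G(g,S)$ be the quotient of $W(g,S)$ by the graphs with an edge. It is a semifree module over $R^{\otimes S}$. We claim that
\begin{equation}\label{open}
G(g,S)\longrightarrow C_*(\NN(g,S),\partial)
\end{equation}
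is a quasi-isomorphism, and argue by induction on $3g-3+|S|$.

The $j$-th graded piece of $W(g,S)$ is
$$\bigoplus_\Gamma\big(G(\Gamma)\otimes_{R^{\otimes2j}}R^{\otimes j}\big)_{\Aut\Gamma}.$$
Here $\Gamma$ runs over the stable graphs with $j$ edges, and the two copies of $R$ at each edge are multiplied. On the other side, gluing maps the pair
$$\coprod_\Gamma\Big(\prod_v\big(\NN(g_v,S_v),\partial\big)\times_{(S^1)^{2j}}(S^1)^j\Big)\Big/\Aut\Gamma$$
to the $j$-th pair of the filtration of $\NN(g,S)$. This is a relative homeomorphism of compact triangulable pairs, and so a homology isomorphism. The tori act with finite stabilizers, because a stable curve has finitely many automorphisms.

For $j\geq1$ the inductive hypothesis applies to every vertex of $\Gamma$. By the K\"unneth theorem, \eqref{borel} and exactness of coinvariants, $W\to N$ is then a quasi-isomorphism on all graded pieces with $j\geq1$. It is a quasi-isomorphism on the total complexes by construction. So it is one on the remaining piece, which is \eqref{open}.

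Now put $\overline G=G\otimes_{R^{\otimes S}}\K$. The map
$$(\NN(g,S),\partial)/(S^1)^S\to(\Mb(g,S),\partial)$$
is a relative homeomorphism. Hence \eqref{open} and \eqref{borel} show that $\overline G(g,S)\to C_*(\Mb(g,S),\partial)$ is a quasi-isomorphism. The $j$-th graded piece of $\Wb(g,S)$ is $\bigoplus_\Gamma\overline G(\Gamma)_{\Aut\Gamma}$. The $j$-th pair of the filtration of $\Mb(g,S)$ receives a relative homeomorphism from
$$\coprod_\Gamma\Big(\prod_v(\Mb(g_v,S_v),\partial)\Big)\Big/\Aut\Gamma.$$
So $\Wb\to\Nb^\circ$ is a quasi-isomorphism on every graded piece, and therefore in every stable type. In the unstable types both sides equal $\II$. Finally, $\Wb$ is the homotopy pushout by left properness. \qed

\end{document}
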